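\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Almost global stability of trapped excited states]{Almost global orbital stability of excited states for trapped Gross--Pitaevskii equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Excited states, orbital stability, Birkhoff normal form, Krein signature, low regularity}

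\subjclass[2020]{35Q55, 35B35, 37K45, 37K55}

\begin{abstract}
In a confining potential, the Gross--Pitaevskii equation has standing waves, such as vortices and dark solitons, which can be spectrally stable although they are saddle points of the energy. We prove that, typically, such waves are nonlinearly stable for very long times. In dimension $d\leq 3$, for a harmonic trap modified by a typical Schwartz potential and for all but countably many chemical potentials, a solution starting $\varepsilon$-close in the energy space to a non-degenerate, spectrally stable wave stays $O(\varepsilon)$-close to its orbit for times $\varepsilon^{-r}$, with $r$ arbitrary. There is no restriction on the size or on the Morse index of the wave.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}
We study the \emph{Gross--Pitaevskii} equation
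\begin{equation}\label{GP}\tag{GP}
i\partial_t u=H_0u+Wu+\sigma|u|^2u,\qquad H_0:=\tfrac12(-\Delta+|x|^2),
\end{equation}
where $u(t,x)\in\C$, $x\in\R^d$, $d\in\{1,2,3\}$, $\sigma\in\{-1,1\}$, and $W$ belongs to the real Schwartz space $\Sch(\R^d;\R)$. It describes a trapped Bose--Einstein condensate. Since $W$ need not be small, the trap may have any smooth shape in a given bounded region.

\medskip

The equation is Hamiltonian. With $(u,v):=\Re\int u\overline v$, it reads $i\partial_tu=\nabla\mathcal E(u)$, where
$$
\mathcal E(u):=\frac12(H_0u+Wu,u)+\frac\sigma4\int|u|^4 .
$$
It is locally well posed in the \emph{energy space}
$$
\Sigma:=\{u\in H^1(\R^d;\C)\ |\ xu\in L^2\},\qquad \|u\|_\Sigma^2:=(H_0u,u),
$$
and it preserves $\mathcal E$ and the mass $\|u\|_{L^2}^2$.

A \emph{standing wave} with \emph{chemical potential} $\mu\in\R$ is a function $\varphi\in\Sigma\setminus\{0\}$ such that $e^{-i\mu t}\varphi$ solves \eqref{GP}. Equivalently, it is a critical point of $S:=\mathcal E-\frac\mu2\|\cdot\|_{L^2}^2$. By elliptic regularity, $\varphi$ is a Schwartz function. Our purpose is to control the distance to its orbit,
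$$
d_\varphi(u):=\inf_{\alpha\in\R}\|u-e^{i\alpha}\varphi\|_\Sigma,
$$
along solutions such that $\varepsilon:=d_\varphi(u(0))\ll1$.

\medskip

If $\varphi$ is a strict local minimizer of the energy at fixed mass, up to the phase, then this distance remains small forever \cite{CL82,We86,GSS87}. But vortices and dark solitons are in general \emph{excited states}, that is, saddle points. Many of them are nevertheless found to be spectrally stable \cite{PLEB99,CPK10,KP12}. The linearized equation then has finitely many oscillating modes of negative energy and infinitely many of positive energy, and the conservation laws do not prevent the nonlinearity from exciting both families at once.

When the positive modes form a continuous spectrum, this mechanism destroys the wave, under a Fermi golden rule assumption \cite{Cu09,KPS15}. In a trap the spectrum is discrete, and the problem is to decide whether spectral stability implies nonlinear stability, at least for very long times. A bounded linearized flow gives times of order $\varepsilon^{-1}$. Leaving aside the situations where an extra symmetry or an exact structure can be used (see e.g.\ \cite{MM13}), we know of no better result for excited states of arbitrary size.

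\medskip

Times of order $\varepsilon^{-r}$ are usually reached by Birkhoff normal forms. For very smooth data, they are known near the zero solution \cite{BG06,GIP09}, near plane waves \cite{FGL13} and near ground states \cite{BBGI25}. In the energy space, Bambusi \cite{Bam99} treated small solutions close to finite dimensional tori, and Bernier and Gr\'ebert \cite{BG22} proved that the low actions of all small solutions are almost preserved (see \cite{AK25} for the harmonic oscillator on $\R$). Their main observation is that, if the frequencies accumulate on the integers, then a small divisor containing a given low mode is bounded from below independently of the other modes. Abou Khalil and Bernier \cite{AKB24} carried this idea over to a symplectic map, the numerical flow of a splitting method. In \cite{BG22,AK25,AKB24}, the solution is bounded beforehand by a coercive energy. Near an excited state there is no such bound, and the frequencies are not explicit.

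\medskip

In this paper, we use the idea of \cite{BG22,AKB24} to control the modes of negative energy, and we let the energy control all the others. We also prove that the required non-resonance condition is typical. The outcome is that, typically, spectral stability implies orbital stability for all polynomial times.

\subsection{Linearization}\label{sub:lin}
Substituting $u=e^{-i\mu t}(\varphi+w)$ in \eqref{GP} and keeping the linear terms gives
\begin{equation}\label{eq:lin}
i\partial_tw=Lw:=hw+\sigma\varphi^2\overline w,\qquad h:=H_0+W-\mu+2\sigma|\varphi|^2 .
\end{equation}
The operator $L$ is the Hessian of $S$ at $\varphi$, and $L(i\varphi)=0$. Complexifying \eqref{eq:lin} leads to the \emph{Bogoliubov eigenvalue problem}
\begin{equation}\label{eq:bog}
\cL a=\omega Ja,\qquad a=\begin{pmatrix}a_+\\a_-\end{pmatrix},\quad
\cL:=\begin{pmatrix}h&\sigma\varphi^2\\ \sigma\overline\varphi^2&h\end{pmatrix},\quad
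J:=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
The operator $J\cL$ has compact resolvent. Its spectrum, counted with algebraic multiplicities, is invariant under $\omega\mapsto\overline\omega$ and $\omega\mapsto-\omega$. We denote by $\langle\cdot,\cdot\rangle$ the Hermitian product of $L^2(\R^d;\C^2)$, and we set
$$
K(a):=\langle Ja,a\rangle\quad(\text{the \emph{Krein form}}),\qquad \kappa:=\mu-\tfrac d2 .
$$

\begin{definition}\label{def:spec}
The wave $\varphi$ is \emph{non-degenerate} if $\ker L=\R\, i\varphi$ and $(\varphi,\chi)\neq0$, where $L\chi=\varphi$. It is \emph{spectrally stable} if the spectrum of $J\cL$ is real. Its \emph{frequencies} are the positive eigenvalues of $J\cL$. A frequency $\omega$ is
\begin{itemize}
\item \emph{anomalous} if it has an eigenvector $a$ such that $K(a)\leq0$;
\item \emph{non-resonant} if it is algebraically simple and no multiple $\ell\omega$, $\ell\in\Z\setminus\{0\}$, lies in the additive group generated by $1$, $\kappa$ and the other frequencies.
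\end{itemize}
\end{definition}

Non-degeneracy is the usual assumption of \cite{We86,GSS87}. It means that $\varphi$ lies on a branch parametrized by $\mu$, along which the derivative of the mass does not vanish. To an eigenvector $a$ of a frequency we attach the \emph{action}
\begin{equation}\label{eq:action}
I_a(u):=|\beta_a(e^{-i\alpha}u-\varphi)|^2,\qquad \beta_a(w):=\int w\,\overline{a_+}-\overline w\,\overline{a_-},\qquad \alpha:=\arg\int u\overline\varphi .
\end{equation}

We also need a notion of typical potential. Let $C_0$ be the Banach space of the real continuous functions on $\R^d$ vanishing at infinity. A \emph{hypersurface} is the zero set of a real $C^1$ function, defined on an open subset of $C_0$, whose differential vanishes nowhere.

\begin{definition}
A subset of $\Sch(\R^d;\R)$ is \emph{negligible} if it is contained in a countable union of hypersurfaces.
\end{definition}

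A negligible set is meagre in $\Sch(\R^d;\R)$. It is also almost surely avoided by the random potential $W_0+\sum_nc_n\xi_nh_n$. Here $W_0\in\Sch$ is fixed, the $h_n$ are the Hermite functions, the $c_n\neq0$ decay rapidly and the $\xi_n$ are independent standard Gaussian variables. Indeed, at each point of a hypersurface some $h_n$ is a transversal direction, and Fubini's theorem applies.

\subsection{Main result}
The notation $A\lesssim_pB$ means $A\leq CB$ with $C$ depending only on $p$ and on $W,\varphi$, which are considered as fixed.

\begin{theorem}\label{thm:main}
There exists a negligible set $\mathcal N\subset\Sch(\R^d;\R)$ such that, for every $W\notin\mathcal N$, there is a countable set $\mathcal C_W\subset\R$ with the following property. Let $\varphi$ be a non-degenerate and spectrally stable standing wave of \eqref{GP} with chemical potential $\mu\notin\mathcal C_W$. For all $r\geq1$, there exists $\varepsilon_0>0$ such that if $u^0\in\Sigma$ satisfies
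$$
\varepsilon:=d_\varphi(u^0)\leq\varepsilon_0,
$$
then the solution with initial datum $u^0$ exists for $|t|\leq\varepsilon^{-r}$ and
\begin{equation}\label{eq:stab}
|t|\leq\varepsilon^{-r}\quad\Longrightarrow\quad d_\varphi(u(t))\lesssim_r\varepsilon .
\end{equation}
Moreover, for every eigenvector $a$ of a frequency,
\begin{equation}\label{eq:act}
|t|\leq\varepsilon^{-r}\quad\Longrightarrow\quad|I_a(u(t))-I_a(u^0)|\lesssim_{r,a}\varepsilon^3 .
\end{equation}
\end{theorem}

The theorem follows from the next two statements. The first one is a stability criterion valid for every potential.

\begin{theorem}\label{thm:crit}
Let $W\in\Sch(\R^d;\R)$ and let $\varphi$ be a non-degenerate, spectrally stable standing wave whose anomalous frequencies are non-resonant. Then, for all $r\geq 1$ and $\varepsilon$ small enough, \eqref{eq:stab} holds, and \eqref{eq:act} holds for every non-resonant frequency.
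\end{theorem}

\begin{proposition}\label{prop:gen}
There exist a negligible set $\mathcal N$ and, for each $W\notin\mathcal N$, a countable set $\mathcal C_W$ such that every frequency of every non-degenerate standing wave with $\mu\notin\mathcal C_W$ is non-resonant.
\end{proposition}

\step{Comments about the spectral assumption.} It cannot be removed. If $J\cL$ has a non-real eigenvalue, then the differential of the map $\Psi_0$ of Section~\ref{sec:ham} has spectral radius larger than $1$, and $\varphi$ is orbitally unstable by \cite[Theorem 5.1.5]{He81}. Thus, for $W\notin\mathcal N$ and $\mu\notin\mathcal C_W$, each non-degenerate wave is either unstable because of an exponentially growing mode, or stable for all polynomial times. In Proposition~\ref{prop:ex}, we check that the second case occurs with any number of anomalous frequencies.

\step{Comments about the potential.} Some non-resonance condition is to be expected. Already with two degrees of freedom, a $2:1$ resonance between modes of opposite energies can produce an instability in time $\varepsilon^{-1}$. We use only the trap as a parameter, and the nonlinearity is the physical one.

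We do not decide the case $W=0$. Theorem~\ref{thm:crit} reduces it to an arithmetic property of the anomalous frequencies, which we have not verified. However, by Krein's theory, spectral stability persists under small perturbations when $K$ is definite on each eigenspace. Such non-degenerate waves of the harmonic trap are therefore covered after an arbitrarily small change of $W$ and $\mu$.

\step{Comments about the size and the regularity.} Long time stability of large non-minimizing solutions has mostly been obtained close to integrable equations on the circle: for times $\varepsilon^{-2}$ near the finite gap tori of KdV \cite{KM21}, and for exponentially long times near those of the Benjamin--Ono equation \cite{BaGe23}. Here there is no underlying integrable equation, and $\varepsilon$ is the only small quantity. The data are merely in $\Sigma$, which is not an algebra for $d\geq2$.

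\subsection{Discussions about the proof}
In Section~\ref{sec:ham}, we remove the gauge symmetry and sample the flow at the period $2\pi$ of the harmonic oscillator. This gives a symplectic map, as in \cite{AKB24}. By Strichartz estimates, it is smooth on the energy space. Its Taylor coefficients are then bounded multilinear maps, and this is all that we use about them. In particular, we do not need the algebra property discussed in \cite{BGR23} (see \cite{BGRo23} for another use of Strichartz estimates in normal forms).

In Section~\ref{sec:bnf}, we show that the eigenvalues of the linearized map have at most two accumulation points. The small divisors which contain a given non-resonant frequency are then bounded from below, whatever the other modes are. This is a qualitative form of the strong non-resonance condition of \cite{BG22}. It yields a partial normal form and a modified action for this frequency.

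Section~\ref{sec:nr} contains the proof of Proposition~\ref{prop:gen}. For linear Schr\"odinger operators, generic simplicity and rational independence of the eigenvalues are derived from properties of the squares of the eigenfunctions \cite{Al75,MS10}. We follow this pattern, but here the wave itself moves with the potential. This adds a nonlocal term to the gradient of each frequency. We separate the contributions by their decay at infinity: relative to $|\varphi|^2$, a mode behaves like $|x|^{\pm2\omega}$, whereas the nonlocal term involves only integer powers of $|x|^{-2}$. Integer frequencies are excluded by a scaling argument.

Finally, in Section~\ref{sec:dyn}, we add the modified actions of the anomalous modes to the energy. The sum is coercive and almost conserved, which closes a bootstrap.

\section{Hamiltonian formalism}\label{sec:ham}

In this section, $\varphi$ is a non-degenerate standing wave. The symplectic form is $\Omega(u,v):=(iu,v)$, and a map is \emph{symplectic} if its differential preserves $\Omega$.

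\subsection{The flow}

\begin{lemma}\label{lem:flow}
For $u^0$ in a neighborhood of $\varphi$ in $\Sigma$, the solution $\Phi^t(u^0)$ of \eqref{GP} exists for $|t|\leq2\pi$ and is a $C^\infty$ function of $u^0$ with values in $C([-2\pi,2\pi];\Sigma)$. The maps $\Phi^t$ are symplectic, commute with the phase rotations and preserve the mass and the energy.
\end{lemma}

\begin{proof}
Local existence, uniqueness, the conservation laws and the local in time Strichartz estimates for $e^{-itH_0}$ are classical \cite[Section 9.2]{Ca03}. Let $X_T$ be the space of the $u\in C([-T,T];\Sigma)$ such that $u,\nabla u,xu\in L^{8/d}_tL^4_x$. The pair $(8/d,4)$ is admissible and $\Sigma\subset L^4$. Hence, by H\"older's inequality, the Duhamel integral of $u_1\overline{u_2}u_3$ is a bounded trilinear map on $X_T$, with norm $O(T^{1-d/4})$. That of $Wu$ has norm $O(T)$.

For small $T$, the solution is therefore the fixed point of a polynomial contraction, and it depends smoothly on the datum. Since $e^{-i\mu t}\varphi$ is global, finitely many such steps cover $[-2\pi,2\pi]$.

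If $w_1,w_2$ solve the equation linearized along a solution $u$, they belong to $C(\Sigma)\cap C^1(\Sigma^*)$. The symmetry of the Hessian of $\mathcal E$ at $u(t)$ then gives $\partial_t\Omega(w_1,w_2)=0$.
\end{proof}

\subsection{Reduction of the gauge symmetry}
We use coordinates of the type of \cite{FGL13}. Let
$$
E:=\Big\{v\in\Sigma\ \Big|\ \int v\overline\varphi=0\Big\},\qquad
\Gamma_m(v):=\Big(1+\frac{m-\|v\|_{L^2}^2}{\|\varphi\|_{L^2}^2}\Big)^{1/2}\varphi+v ,
$$
and let $P$ be the $L^2$-orthogonal projector on $E$. We regard $E$ as a real space. Every $u$ close to the orbit of $\varphi$ can be written uniquely as $u=e^{i\alpha}\Gamma_m(v)$, with $\alpha\in\R/2\pi\Z$ and $(v,m)\in E\times\R$ small. These coordinates are smooth, and $m=\|u\|_{L^2}^2-\|\varphi\|_{L^2}^2$ is a constant of motion. The function $S\circ\Gamma_0$ has a critical point at $0$, with Hessian
$$
Q(v,v'):=(Lv,v'),\qquad v,v'\in E .
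$$
We write $Q(v):=Q(v,v)$.

\begin{lemma}\label{lem:Q}
The form $Q$ defines an isomorphism $E\to E^*$ and has finitely many negative directions.
\end{lemma}

\begin{proof}
It is a compact perturbation of $\|\cdot\|_\Sigma^2$, so it is enough to check that its kernel is trivial. If $v$ is in the kernel, then $Lv=c_1\varphi+c_2i\varphi$ with $c_1,c_2\in\R$. Pairing with $i\varphi$ gives $c_2=0$, so $v=c_1\chi+c_3i\varphi$. Then $(v,\varphi)=0$ gives $c_1=0$, and $(v,i\varphi)=0$ gives $v=0$.
\end{proof}

By the implicit function theorem, $S\circ\Gamma_m$ has a critical point $v_m$, smooth in $m$, with $v_0=0$. By gauge invariance, $\Gamma_m(v_m)$ is a critical point of $\mathcal E$ at fixed mass, so it is a standing wave. From now on, we use the variable $z:=v-v_m$. We have
\begin{equation}\label{eq:dist}
\|z\|_\Sigma+|m|\lesssim d_\varphi(u)\lesssim\|z\|_\Sigma+|m| .
\end{equation}
We write $O_n$ for a smooth function of $(z,m)$ bounded by $C(\|z\|_\Sigma+|m|)^n$ near the origin. The reduced flow $\Psi_m^t$ is defined, for $|t|\leq2\pi$, by
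$$
\Phi^t(\Gamma_m(v_m+z))=e^{i\alpha}\,\Gamma_m(v_m+\Psi_m^t(z)),
$$
where $\alpha$ depends on $(t,z,m)$. We set
$$
\Psi_m:=\Psi_m^{2\pi},\qquad B:=-iPL,\qquad U:=e^{2\pi B}.
$$

\begin{lemma}\label{lem:red}
The maps $\Psi^t_m$ are smooth in $(z,m)$ and symplectic in $z$. They satisfy $\Psi^t_m(0)=0$ and, uniformly in $t$, $\Psi_m^t(z)=e^{tB}z+O_2$. They preserve
$$
S_m(z):=S(\Gamma_m(v_m+z))-S(\Gamma_m(v_m))=\tfrac12Q(z)+O_3 .
$$
\end{lemma}

\begin{proof}
The differential of $\Gamma_m$ sends $b\in E$ to $b$ plus a real multiple of $\varphi$, so $\Gamma_m$ is symplectic. The dependence of $\alpha$ on $z$ only adds to the tangent vectors multiples of $iu$, where $u$ is the base point. These are $\Omega$-orthogonal to every vector tangent to the sphere of fixed mass. Hence $\Psi_m^t$ is symplectic.

We have $\Psi_m^t(0)=0$ because $\Gamma_m(v_m)$ is a standing wave. The differential of $\Psi^t_0$ at $0$ sends $z$ to $Pw(t)$, where $w$ solves \eqref{eq:lin} with $w(0)=z$. Since $(w(t),\varphi)=0$, the difference $w-Pw$ is a real multiple of $i\varphi$. Thus $\partial_tPw=BPw$. The claims about $S_m$ follow from the conservation laws and from $\dd S_m(0)=0$.
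\end{proof}

\subsection{Diagonalization of the linear part}
The operator $-iL$ vanishes on $i\varphi$ and takes its values in the hyperplane $\{(\cdot,\varphi)=0\}$. The operator it induces on this hyperplane modulo $i\varphi$ is $B$. Hence the eigenvalues of $B$ on the complexification $E_\C$ are the numbers $-i\omega$, where $\omega$ is a nonzero eigenvalue of $J\cL$, with the same algebraic multiplicities. On the eigenvector corresponding to $a$, the Hermitian extension of $Q$ equals $\frac12\langle\cL a,a\rangle=\frac12\omega K(a)$.

By Lemma~\ref{lem:Q}, $B^{-1}$ is a compact operator on $E$. It satisfies
\begin{equation}\label{eq:QO}
Q(B^{-1}v,v')=\Omega(v,v').
\end{equation}

We use the following theorem of Pontryagin \cite{Po44} (see also \cite[Chapter IX]{Bo74}). \emph{Consider, on a Hilbert space, the Hermitian form given by a bounded invertible self-adjoint operator whose negative subspace has finite dimension $n$. Every bounded operator which is symmetric for this form has an invariant subspace of dimension $n$ on which the form is nonpositive.}

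\begin{lemma}\label{lem:diag}
Assume that $\varphi$ is spectrally stable and that its anomalous frequencies are simple. Then there are finitely many of them. Moreover, $E$ has an equivalent Hilbert norm $\|\cdot\|$ and a decomposition $E=\bigoplus_\omega E_\omega$ into finite dimensional $B$-invariant subspaces, indexed by the frequencies, such that:
\begin{itemize}
\item the $E_\omega$ are orthogonal for $\|\cdot\|$, for $Q$ and for $\Omega$;
\item on $E_\omega$, the operator $B$ is skew-adjoint and $B^2=-\omega^2$;
\item on $E_\omega$, $Q=-\|\cdot\|^2$ if $\omega$ is anomalous, and $Q=\|\cdot\|^2$ otherwise.
\end{itemize}
In particular, $e^{tB}$ is an isometry, and $E_\omega$ is a plane if $\omega$ is simple.
\end{lemma}

\begin{proof}
By \eqref{eq:QO}, $T:=iB^{-1}$ is $Q$-symmetric on $E_\C$. Let $F$ be the invariant subspace given by Pontryagin's theorem. Each eigenvalue of $T_{|F}$ has a nonpositive eigenvector. It thus comes from an anomalous frequency, and it is simple. So $F$ is spanned by eigenvectors with distinct real eigenvalues, which are mutually $Q$-orthogonal.

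None of these eigenvectors is isotropic. Otherwise, if $\lambda$ is its eigenvalue, it would be $Q$-orthogonal to $\ker(T-\lambda)$. By the Fredholm alternative it would lie in the range of $T-\lambda$, contradicting simplicity.

Hence $F$ is a maximal negative definite subspace, and $Q$ is coercive on its $Q$-orthogonal complement. Any eigenvector outside $F$ lies in this complement. Therefore $F$ is the span of all the nonpositive eigenvectors. In particular, it is the complexification of a real subspace $E_-$.

Let $E_+$ be the $Q$-orthogonal complement of $E_-$ in $E$, and set $\|v_++v_-\|^2:=Q(v_+)-Q(v_-)$ for $v_\pm\in E_\pm$. For this norm, $B^{-1}$ is compact, injective and skew-adjoint. The spectral theorem and \eqref{eq:QO} give the result.
\end{proof}

We denote by $\Pi_\omega$ the orthogonal projector on $E_\omega$.

\section{Birkhoff normal form}\label{sec:bnf}

In this section, $\varphi$ satisfies the assumptions of Theorem~\ref{thm:crit}.

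\subsection{Small divisors}

\begin{lemma}\label{lem:acc}
As the frequency $\omega$ goes to $+\infty$, $\operatorname{dist}(\omega+\kappa,\Z)$ goes to $0$.
\end{lemma}

\begin{proof}
Let $P_k$ be the spectral projector of $H_0$ for the eigenvalue $k+d/2$, and let $\zeta(x):=(1+|x|^2)^{-1}$, which is in $L^2$. We have
$$
\zeta P_k\zeta=\frac1{2\pi}\int_0^{2\pi}e^{it(k+d/2)}\,\zeta e^{-itH_0}\zeta\,\dd t .
$$
The integrand is bounded on $L^2$. By Mehler's formula, it is continuous in Hilbert--Schmidt norm for $t\notin\pi\Z$. The Riemann--Lebesgue lemma gives $\|\zeta P_k\|^2=\|\zeta P_k\zeta\|\to0$ as $k\to\infty$.

Now let $a$ be an eigenvector of $\omega$, normalized in $L^2$. The second line of \eqref{eq:bog} gives $\|a_-\|_{L^2}\lesssim\omega^{-1}$ for large $\omega$. The first one reads
\begin{equation}\label{eq:first}
(H_0-\mu-\omega)a_+=-(W+2\sigma|\varphi|^2)a_+-\sigma\varphi^2a_- .
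\end{equation}
Its right hand side is bounded in $L^2$. By the Cauchy--Schwarz inequality,
$$
\|\zeta a_+\|_{L^2}\leq\sum_k\|\zeta P_k\|\,\|P_ka_+\|_{L^2}\lesssim\Big(\sum_k\frac{\|\zeta P_k\|^2}{1+(k-\kappa-\omega)^2}\Big)^{1/2}\mathop{\longrightarrow}_{\omega\to+\infty}0 .
$$
So the right hand side of \eqref{eq:first} goes to $0$ in $L^2$, while $\|a_+\|_{L^2}\to1$. Hence $\mu+\omega$ approaches the spectrum of $H_0$.
\end{proof}

From now on, we fix a non-resonant frequency $\omega$. The spectrum of $U$ on the orthogonal complement of $E_\omega$ is the compact set
$$
\Lambda:=\text{closure of }\{e^{\pm2\pi i\omega'}\ |\ \omega'\neq\omega\text{ is a frequency}\}.
$$
By Lemma~\ref{lem:acc}, taking the closure only adds the points $e^{\pm2\pi i\kappa}$. Definition~\ref{def:spec} and the compactness of $\Lambda$ give the following uniform bound.

\begin{corollary}\label{cor:div}
For all $\ell\in\Z\setminus\{0\}$ and all $q\geq0$,
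$$
\min_{\lambda_1,\dots,\lambda_q\in\Lambda}\big|e^{2\pi i\ell\omega}\lambda_1\cdots\lambda_q-1\big|>0 .
$$
\end{corollary}

\subsection{The cohomological equation}
Let $Z:=\omega^{-1}B\Pi_\omega$ and $R_\alpha:=e^{\alpha Z}$. The map $R_\alpha$ is the rotation of angle $\alpha$ in the plane $E_\omega$, and the identity on its complement. It is symplectic and commutes with $U$. For a map $X:E\times\R\to E$, we set
$$
\overline X(z,m):=\frac1{2\pi}\int_0^{2\pi}R_{-\alpha}X(R_\alpha z,m)\,\dd\alpha,\qquad (\mathcal UX)(z,m):=U^{-1}X(Uz,m).
$$
In what follows, $\dd$ is the differential with respect to $z$.

\begin{definition}
For $n\geq2$, $\mathscr X_n$ is the space of the continuous homogeneous polynomials $X:E\times\R\to E$ of degree $n$ such that $X(0,m)=0$, $\overline X=0$ and
\begin{equation}\label{eq:infsym}
\forall b,b'\in E,\qquad\Omega(\dd X\,b,b')+\Omega(b,\dd X\,b')=0 .
\end{equation}
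It is a Banach space for the supremum norm on $\{\|z\|\leq1,\ |m|\leq1\}$.
\end{definition}

\begin{lemma}\label{lem:coho}
The operator $\mathcal U-1$ is invertible on $\mathscr X_n$.
\end{lemma}

\begin{proof}
We write $X=\sum_{q=1}^nm^{n-q}X_q(z,\dots,z)$ with $X_q$ symmetric and $q$-linear, and we extend $X_q$ to $E_\C$. We split $E_\C=F_+\oplus F_-\oplus F_0$, where $R_\alpha$ acts by $e^{i\alpha}$, $e^{-i\alpha}$ and $1$ respectively. The space of the bounded $q$-linear maps $E_\C^q\to E_\C$ splits accordingly into finitely many blocks, one summand being chosen for each argument and one for the value. On a block, conjugation by $R_\alpha$ is the multiplication by $e^{i\ell\alpha}$ for some $\ell\in\Z$. The condition $\overline X=0$ means that the components with $\ell=0$ vanish.

On a block, $\mathcal U$ is $e^{2\pi i\ell\omega}$ times a product of at most $q+1$ commuting operators. Each of them is the composition with $U^{\pm1}_{|F_0}$ in one slot, so its spectrum lies in $\Lambda$. The spectrum of a product of commuting operators is contained in the product of their spectra. By Corollary~\ref{cor:div}, $\mathcal U-1$ is thus invertible on each block with $\ell\neq0$. By polarization, there is $c>0$ such that $\|(\mathcal U-1)X\|\geq c\|X\|$ on $\mathscr X_n$.

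Finally, $\mathcal U$ is an isometry of $\mathscr X_n$. So, for $\eta>0$, the operator $\mathcal U-1-\eta$ is invertible on $\mathscr X_n$ by a Neumann series. For $\eta\leq c/2$, its inverse has norm at most $2/c$. Taking $\eta<c/2$, another Neumann series inverts $\mathcal U-1$.
\end{proof}

\subsection{The Birkhoff normal form theorem}

\begin{theorem}\label{thm:bnf}
For all $n\geq2$, there is a smooth family of symplectic local diffeomorphisms $\tau_m(z)=z+O_2$, with $\tau_m(0)=0$, such that the Taylor polynomial of degree $n-1$ in $(z,m)$ of $\tau_m^{-1}\circ\Psi_m\circ\tau_m$ commutes with all the rotations $R_\alpha$.
\end{theorem}

\begin{proof}
For $n=2$, the identity is suitable. Assume that the result holds for some $n$. Let $G$ be the conjugated map, and let $G_1=U,G_2,\dots$ be the homogeneous terms of its Taylor expansion. Since $G$ is symplectic, the terms of degree $n-1$ in $\Omega(\dd G\,b,\dd G\,b')$ cancel:
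$$
\Omega(\dd G_nb,Ub')+\Omega(Ub,\dd G_nb')=-\sum_{\substack{j+k=n+1\\2\leq j,k<n}}\Omega(\dd G_jb,\dd G_kb').
$$
By the induction hypothesis, the right hand side is unchanged if $R_\alpha$ is applied to $z$, $b$ and $b'$. Subtracting the average of this identity, we find that $X:=U^{-1}(G_n-\overline{G_n})$ satisfies \eqref{eq:infsym}. Hence $X\in\mathscr X_n$.

Let $Y:=(\mathcal U-1)^{-1}X\in\mathscr X_n$, and let $\tau$ be the time one flow of $Y(\cdot,m)$. It is defined near the origin and fixes $z=0$. It is symplectic by \eqref{eq:infsym}, and $\tau=z+Y+O_{n+1}$. The map $\tau^{-1}\circ G\circ\tau$ has the same terms as $G$ up to degree $n-1$. Its term of degree $n$ is
$$
G_n+U(Y-\mathcal UY)=\overline{G_n},
$$
which commutes with the rotations.
\end{proof}

\begin{corollary}\label{cor:mod}
For all $n\geq2$, there is a smooth function $\mathcal I_\omega$ such that
$$
\mathcal I_\omega(z,m)=\|\Pi_\omega z\|^2+O_3\qquad\text{and}\qquad\mathcal I_\omega(\Psi_m(z),m)-\mathcal I_\omega(z,m)=O_{n+1}.
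$$
\end{corollary}

\begin{proof}
Let $G:=\tau_m^{-1}\circ\Psi_m\circ\tau_m$ and $N(z):=\frac12\Omega(Zz,z)$. By \eqref{eq:QO}, $N(z)=\pm(2\omega)^{-1}\|\Pi_\omega z\|^2$, and $\dd N(z)b=\Omega(Zz,b)$. Differentiating the commutation relation in $\alpha$ gives $ZG(z)=\dd G(z)Zz+O_n$. Since $G$ is symplectic,
$$
\dd(N\circ G-N)(z)b=\Omega(ZG(z),\dd G(z)b)-\Omega(Zz,b)=\Omega(O_n,\dd G(z)b).
$$
As $G$ fixes $z=0$, we get $N\circ G-N=O_{n+1}$. We take $\mathcal I_\omega:=\|\Pi_\omega\tau_m^{-1}(z)\|^2$.
\end{proof}

\section{Non-resonance conditions}\label{sec:nr}

This section is devoted to Proposition~\ref{prop:gen}. Here $\varphi$ is non-degenerate, but it need not be spectrally stable. We write $x=\rho\theta$ with $\rho=|x|$.

\subsection{Behavior at infinity}
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:far}
Let $\kappa_1,\dots,\kappa_q\in\R$, and let $w_1,\dots,w_q\in\Sigma$ solve
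$$
(H_0-\tfrac d2-\kappa_j)w_j=\sum_kp_{jk}w_k+s_j,
$$
where the $p_{jk}$ and the $e^{\rho^2/2}s_j$ are Schwartz functions. Then the $w_j$ are Schwartz functions, all the derivatives of $F_j:=e^{\rho^2/2}w_j$ grow at most polynomially, and there are asymptotic expansions
$$
F_j(\rho\theta)\sim\sum_{k\geq0}A_{j,k}(\theta)\,\rho^{\kappa_j-2k},\qquad\rho\to+\infty .
$$
If $A_{j,0}\equiv0$, then $F_j$ is a Schwartz function. If all the $s_j$ and all the $A_{j,0}$ vanish identically, then $w=0$.
\end{lemma}

The lemma applies to $\varphi$, with exponent $\kappa$. It also applies to an eigenvector $a=(a_+,a_-)$ of a frequency $\omega$, with exponents $\kappa\pm\omega$. We denote by $A_a^\pm(\theta)$ the two leading coefficients. They are linear in $a$, and if $a\neq 0$ they do not both vanish identically.

\subsection{Variation of the frequencies}\label{sub:var}
Let $\mathscr V\supset C_0$ be the Banach space of the real continuous functions $V$ such that $V/(1+|x|^2)$ is bounded. They act boundedly from $\Sigma$ to $\Sigma^*$. We fix $\mu$ and replace $W$ by a nearby $V\in\mathscr V$.

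We apply the implicit function theorem in $\varphi+(i\varphi)^\perp$ to the equation $\nabla S=0$, projected on $(i\varphi)^\perp$. The remaining scalar equation follows from the identity $(\nabla S(u),iu)=0$. We get a real analytic map $V\mapsto\varphi(V)\in\Sigma$ which gives, up to the phase, all the standing waves close to $\varphi$. Its derivative $\delta\varphi$ in a direction $\delta V$ satisfies
\begin{equation}\label{eq:dphi}
L\,\delta\varphi=-\delta V\varphi .
\end{equation}
The corresponding operator $\cL(V):\Sigma^2\to(\Sigma^*)^2$ is analytic in $V$. We denote its derivative by $\delta\cL$. A change of phase does not affect the eigenvalues or their multiplicities.

Let $\omega$ be a frequency of algebraic multiplicity $k$. For $V$ close to $W$, $J\cL(V)$ has $k$ eigenvalues close to $\omega$. Their symmetric polynomials are analytic in $V$, by the Riesz formula. We denote their mean by $\widehat\omega(V)$. It is real, by the symmetry of the spectrum.

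\begin{lemma}\label{lem:scal}
The differential of $\widehat\omega$ at $W$ does not vanish on $C_0$.
\end{lemma}

\begin{proof}
For $\lambda$ close to $1$, the function $\lambda\varphi(\lambda\,\cdot)$ is a standing wave, with the same $\mu$, for the potential
$$
W_\lambda(x):=\lambda^2\big(\tfrac12|\lambda x|^2+W(\lambda x)-\mu\big)-\tfrac12|x|^2+\mu .
$$
Its Bogoliubov eigenvalues are those of $\varphi$ multiplied by $\lambda^2$. The curve $\lambda\mapsto W_\lambda$ is $C^1$ in $\mathscr V$. Hence its velocity $W'$ at $\lambda=1$ satisfies $\dd\widehat\omega(W)W'=2\omega\neq0$.

Let $W'_n\in C_0$ be the product of $W'$ with a cutoff function of $x/n$. For each $y\in\Sigma$, we have $W'_ny\to W'y$ in $\Sigma^*$. By \eqref{eq:dphi}, the corresponding $\delta\varphi$ converge in $\Sigma$, so the corresponding $\delta\cL$ converge strongly. Now $k\,\dd\widehat\omega=\operatorname{tr}(\mathcal PJ\,\delta\cL\,\mathcal P)$, where the Riesz projector $\mathcal P$ has finite rank. Thus $\dd\widehat\omega(W)W_n'\to2\omega$.
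\end{proof}

Let $N_\omega:=\ker(\cL-\omega J)$. For $a\in N_\omega$, we set
$$
s_a:=4\sigma\big(\varphi\,(|a_+|^2+|a_-|^2)+\overline\varphi\,a_+\overline{a_-}\big).
$$
Pairing the first line of \eqref{eq:bog} with $a_+$ shows that $\int\varphi^2a_-\overline{a_+}$ is real. This means that $(s_a,i\varphi)=0$. So there is a unique $\psi_a\in\Sigma$ such that $L\psi_a=-s_a$ and $(\psi_a,i\varphi)=0$. We define
$$
D_a:=|a_+|^2+|a_-|^2+\Re(\overline\varphi\,\psi_a).
$$

\begin{lemma}\label{lem:der}
For $a\in N_\omega$ and $\delta V\in C_0$, we have $\langle\delta\cL\,a,a\rangle=\int\delta V\,D_a$.
\end{lemma}

\begin{proof}
Differentiating the coefficients of $\cL$ gives
$$
\langle\delta\cL\,a,a\rangle=\int\delta V(|a_+|^2+|a_-|^2)+(\delta\varphi,s_a).
$$
By \eqref{eq:dphi}, $(\delta\varphi,s_a)=-(L\,\delta\varphi,\psi_a)=(\delta V\varphi,\psi_a)$.
\end{proof}

The following lemma is the main point of this section.

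\begin{lemma}\label{lem:ind}
\begin{enumerate}
\item Let $a_1,\dots,a_q$ be eigenvectors of distinct non-integer frequencies. Then the functions $D_{a_1},\dots,D_{a_q}$ are linearly independent.
\item If $\omega\notin\Z$ and $\dim N_\omega\geq2$, there are $a_1,a_2\in N_\omega\setminus\{0\}$ such that $D_{a_1}$ is not a multiple of $D_{a_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $e^{\rho^2/2}s_a$ is Schwartz. So Lemma~\ref{lem:far} applies to $(\psi_a,\overline{\psi_a})$, with both exponents equal to $\kappa$. Along each ray, $e^{\rho^2}\rho^{-2\kappa}\Re(\overline\varphi\psi_a)$ therefore has an asymptotic expansion in the powers $\rho^{-2k}$, $k\geq 0$. A linear combination of such functions either decays faster than every power, or is equivalent to a nonzero multiple of some $\rho^{-2k}$.

Consequently, setting $n_a:=e^{\rho^2}\rho^{-2\kappa}(|a_+|^2+|a_-|^2)$, we have $\sum c_jD_{a_j}\neq0$ as soon as, along one ray,
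\begin{equation}\label{eq:ray}
\sum_jc_jn_{a_j}=\rho^{2e}(c+o(1))\qquad\text{with }c\neq0\text{ and }e\notin\Z .
\end{equation}

For (1), let $\omega_j$ be the frequency of $a_j$. We set $(e_j,A_j):=(\omega_j,A_{a_j}^+)$ if $A_{a_j}^+\not\equiv0$, and $(e_j,A_j):=(-\omega_j,A^-_{a_j})$ otherwise. By Lemma~\ref{lem:far}, $A_j\not\equiv0$ and
$$
n_{a_j}=\rho^{2e_j}(|A_j(\theta)|^2+o(1)).
$$
The $e_j$ are distinct and are not integers. Given a nontrivial combination, we choose the index $j$ with $c_j\neq0$ for which $e_j$ is the largest, and a ray on which $A_j\neq0$. Then \eqref{eq:ray} holds.

For (2), we set $(e,A_a):=(\omega,A_a^+)$ if $A_a^+\not\equiv0$ for some $a\in N_\omega$, and $(e,A_a):=(-\omega,A_a^-)$ otherwise. Then $n_a=\rho^{2e}(|A_a(\theta)|^2+o(1))$ for all $a\in N_\omega$. We pick $a_1$ and $\theta$ such that $A_{a_1}(\theta)\neq0$. Then we pick $a_2\neq0$ in the kernel of the linear form $a\mapsto A_a(\theta)$. For every $c_2\in\R$, the function $n_{a_1}+c_2n_{a_2}$ satisfies \eqref{eq:ray} on this ray.
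\end{proof}

We also need a Lyapunov--Schmidt reduction. For $(V,\omega')\in\mathscr V\times\R$ close to $(W,\omega)$, the Hermitian operator $\cL(V)-\omega'J$ has an invertible compression to $N_\omega^\perp$. Its Schur complement $M(V,\omega')$ is a Hermitian form on $N_\omega$, which is analytic in $(V,\omega')$. It vanishes if and only if $\dim\ker(\cL(V)-\omega'J)=\dim N_\omega$. By Lemma~\ref{lem:der}, its differential at $(W,\omega)$ is
\begin{equation}\label{eq:schur}
\delta M(a,a)=\int\delta V\,D_a-\delta\omega'\,K(a).
\end{equation}

By the Fredholm alternative, $a\in N_\omega$ starts a nontrivial Jordan chain if and only if $Ja$ is orthogonal to $N_\omega$. In particular, if $\omega$ is simple and $a$ is an eigenvector, then $K(a)\neq0$. In this case $M(V,\widehat\omega(V))=0$ for all $V$, and so
\begin{equation}\label{eq:grad}
\dd\widehat\omega(W)\,\delta V=K(a)^{-1}\int\delta V\,D_a .
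\end{equation}

\subsection{Proof of Proposition \ref{prop:gen}}
We call \emph{configuration} a potential $W\in\Sch$, together with a non-degenerate wave $\varphi$ and a finite list of its frequencies. Lists of a given length give a subset of the separable space $C_0\times\Sigma\times\R^q$.

In Steps 1 to 3, $\mu$ is fixed, and we consider countably many classes of configurations. For each class, we show that every configuration has a neighborhood, within the class, whose potentials lie in one hypersurface. By the Lindel\"of property, the potentials occurring in the class then form a negligible set.

\step{Step 1: integer frequencies.} Given integers $j,k\geq1$, consider the class for which $\omega=j$ is a frequency of algebraic multiplicity $k$. Near one such configuration, all the others satisfy $\widehat\omega(V)=j$. This is a hypersurface by Lemma~\ref{lem:scal}.

\step{Step 2: multiple frequencies.} Given $k\geq2$ and $g\geq1$, consider the class for which $\omega\notin\Z$ has algebraic multiplicity $k$ and geometric multiplicity $g$. Near one such configuration, all the others have frequency $\widehat\omega(V)$ and satisfy $M(V,\widehat\omega(V))=0$. It suffices to show that one of the real functions $V\mapsto M(V,\widehat\omega(V))(a,a)$ has a nonzero differential at $W$. If this fails, then \eqref{eq:schur} gives
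\begin{equation}\label{eq:scalar}
\forall a\in N_\omega,\ \forall\delta V\in C_0,\qquad\int\delta V\,D_a=K(a)\,\dd\widehat\omega(W)\,\delta V .
\end{equation}
If $K(a)=0$ for some $a\in N_\omega\setminus\{0\}$, then $D_a=0$, contrary to Lemma~\ref{lem:ind}(1). Otherwise there is no nontrivial Jordan chain, so $g=k\geq2$. Then \eqref{eq:scalar} shows that $D_a/K(a)$ does not depend on $a\neq0$, contrary to Lemma~\ref{lem:ind}(2).

\step{Step 3: linear relations.} Given $\ell\in(\Z\setminus\{0\})^q$ and $j,j'\in\Z$, consider the class for which $\omega_1,\dots,\omega_q$ are distinct simple non-integer frequencies such that
\begin{equation}\label{eq:rel}
\ell_1\omega_1+\dots+\ell_q\omega_q=j+j'\kappa .
\end{equation}
Near one such configuration, all the others satisfy $\sum_n\ell_n\widehat\omega_n(V)=j+j'\kappa$. By \eqref{eq:grad}, the gradient of the left hand side is $\sum_n\ell_nK(a_n)^{-1}D_{a_n}$. It is nonzero by Lemma~\ref{lem:ind}(1), so we get a hypersurface again.

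\step{Step 4: conclusion.} Let $\mathcal N$ be the union, over all rational $\mu$, of the negligible sets obtained above. We fix $W\notin\mathcal N$. If $\mu$ is rational, then the frequencies of every non-degenerate wave are simple and satisfy no relation \eqref{eq:rel}.

We now let $\mu$ vary. This amounts to adding a constant, which is an element of $\mathscr V$, to the potential. So, up to the phase, each non-degenerate wave lies on a unique local analytic branch parametrized by $\mu$. The nearby waves of this branch are non-degenerate.

Near a frequency of multiplicity $k\geq2$, the values of $\mu$ for which the $k$ nearby eigenvalues coincide are the common zeros of finitely many real analytic functions. At such a value, the common eigenvalue $\widehat\omega$ is a multiple frequency. So these zeros are all irrational, and they form a discrete set. Similarly, near distinct simple frequencies satisfying \eqref{eq:rel}, the function
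$$
\mu\mapsto\sum_n\ell_n\widehat\omega_n-j-j'(\mu-d/2)
$$
is analytic and has no rational zero. Its zeros form a discrete set.

By the Lindel\"of property again, only countably many $\mu$ carry a non-degenerate wave having a multiple frequency or a relation \eqref{eq:rel}. They form the set $\mathcal C_W$. \qed

\section{Dynamical consequences}\label{sec:dyn}

\subsection{Orbital stability and almost preservation of the actions}
We prove Theorem~\ref{thm:crit}. With Proposition~\ref{prop:gen}, it implies Theorem~\ref{thm:main}. We may assume that $r$ is an integer. We only consider $t\geq0$, since negative times are treated in the same way with $\Psi_m^{-1}$.

\step{Step 1: a coercive modified energy.} We apply Corollary~\ref{cor:mod}, with $n=r+2$, to each of the finitely many anomalous frequencies. We set
$$
\mathcal F(z,m):=S_m(z)+\sum_{\omega\ \mathrm{anomalous}}\mathcal I_\omega(z,m).
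$$
On an anomalous plane, the quadratic part of $\mathcal F$ is $-\frac12\|\cdot\|^2+\|\cdot\|^2$, by Lemmas~\ref{lem:red} and~\ref{lem:diag}. Hence
\begin{equation}\label{eq:F}
\mathcal F(z,m)=\tfrac12\|z\|^2+O_3,\qquad\mathcal F(\Psi_m(z),m)-\mathcal F(z,m)=O_{r+3}.
\end{equation}

\step{Step 2: the bootstrap.} Let $(z_0,m)$ be the coordinates of $u^0$. By \eqref{eq:dist}, $\|z_0\|+|m|\leq C_1\varepsilon$, where $C_1$ depends only on $W$ and $\varphi$. We set $z_{j+1}:=\Psi_m(z_j)$, and we claim that
\begin{equation}\label{eq:boot}
j\leq\varepsilon^{-r}\quad\Longrightarrow\quad\|z_j\|\leq2C_1\varepsilon .
\end{equation}
Assume that this bound holds for all $j<l$, where $l\leq\varepsilon^{-r}$. Then $z_l$ is well defined and $\|z_l\|\lesssim\varepsilon$. Summing the second estimate of \eqref{eq:F} and using the first one, we get
$$
\tfrac12\|z_l\|^2\leq\tfrac12\|z_0\|^2+C_r\varepsilon^3+C_r\,l\,\varepsilon^{r+3}\leq\tfrac12C_1^2\varepsilon^2+2C_r\varepsilon^3 .
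$$
For small $\varepsilon$, this proves \eqref{eq:boot}.

By Lemma~\ref{lem:flow} and gauge invariance, the solution exists for $0\leq t\leq\varepsilon^{-r}$. At time $2\pi j+t'$, with $0\leq t'\leq2\pi$, its coordinate is
\begin{equation}\label{eq:inter}
z(2\pi j+t')=\Psi_m^{t'}(z_j)=e^{t'B}z_j+O(\varepsilon^2).
\end{equation}
With \eqref{eq:dist}, this gives \eqref{eq:stab}.

\step{Step 3: the actions.} Let $a$ be an eigenvector of a non-resonant frequency $\omega$. Since $I_a(u(t))\lesssim_a\varepsilon^2$, it is enough to prove \eqref{eq:act} for $\varepsilon$ small in terms of $a$. We sum the estimate of Corollary~\ref{cor:mod} along the sequence $(z_j)$. Using \eqref{eq:boot} and \eqref{eq:inter}, we get
\begin{equation}\label{eq:Pi}
\big|\,\|\Pi_\omega z(t)\|^2-\|\Pi_\omega z_0\|^2\big|\lesssim_{r,a}\varepsilon^3,\qquad 0\leq t\leq\varepsilon^{-r}.
\end{equation}

It remains to compare this quantity with $I_a$. By \eqref{eq:bog}, every solution of \eqref{eq:lin} satisfies $\beta_a(w(t))=e^{-i\omega t}\beta_a(w(0))$. Applying this to the solutions $i\varphi$ and $\chi-it\varphi$, we get $\beta_a(i\varphi)=\beta_a(\chi)=0$. The derivative at $m=0$ of the family of standing waves $\Gamma_m(v_m)$ is a combination of $\chi$ and $i\varphi$. Hence
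$$
\beta_a\big(\Gamma_m(v_m+z)-\varphi\big)=\beta_a(z)+O_2 .
$$
Moreover, $\beta_a(e^{tB}z)=e^{-i\omega t}\beta_a(z)$. So $\beta_a$ vanishes on $E_{\omega'}$ for $\omega'\neq\omega$, and $|\beta_a|^2$ is invariant under the rotations of the plane $E_\omega$. Therefore $I_a=c_a\|\Pi_\omega z\|^2+O_3$ for some constant $c_a$, and \eqref{eq:act} follows from \eqref{eq:Pi}. \qed

\subsection{Excited states of any Morse index}
We check that Theorem~\ref{thm:main} applies to waves which are not minimizers. The bifurcation argument is classical.

\begin{proposition}\label{prop:ex}
For $W$ outside a negligible set, the eigenvalues $\lambda_1<\lambda_2<\cdots$ of $H_0+W$ are simple. Moreover, each $\lambda_k$ is an endpoint of an interval of chemical potentials carrying non-degenerate, spectrally stable standing waves with exactly $k-1$ anomalous frequencies.
\end{proposition}

\begin{proof}
For an eigenfunction $f$ of $H_0+W$, the roles of $D_a$ and $K(a)$ are played by $|f|^2$ and $\|f\|_{L^2}^2$. Both parts of Lemma~\ref{lem:ind} hold for these functions, with the same proof. No restriction on the eigenvalues is needed, since the term $\Re(\overline\varphi\psi_a)$ is absent. Steps 2 and 3 of the proof of Proposition~\ref{prop:gen} then show that, outside a negligible set, the eigenvalues are simple and no three of them are in arithmetic progression.

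Let $f_k$ be a real normalized eigenfunction for $\lambda_k$. By \cite{CR71}, there is a smooth branch of real standing waves
$$
\varphi=sf_k+O(s^3),\qquad\mu=\lambda_k+\sigma s^2\int f_k^4+O(s^4).
$$
For small $s>0$, the only eigenvalue of $L$ close to $0$ on imaginary functions is $0$, and it is simple. On real functions, the only one is $2\sigma s^2\int f_k^4+O(s^4)\neq0$. Since $\chi=\partial_\mu\varphi$ satisfies $(\varphi,\chi)\neq0$, the wave is non-degenerate.

As $s\to0$, $Q$ tends to the form of $H_0+W-\lambda_k$ on $f_k^\perp$, so it has $2(k-1)$ negative directions. At $s=0$, the eigenvalues $\pm(\lambda_k-\lambda_j)$, $j<k$, of $J\cL$ are simple, and $\langle\cL a,a\rangle<0$ on their eigenvectors. For small $s$, they remain real and simple, with the same sign. Their eigenvectors thus span a maximal negative subspace for $Q$. Every other eigenvector of $B$ is $Q$-orthogonal to this subspace, hence $Q$-positive. The corresponding $\omega$ is therefore real, and $|\omega|$ is not anomalous.
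\end{proof}

\section{Conclusion}

In a typical trap, the long time stability of a non-degenerate standing wave is decided by the linearized equation, except for countably many chemical potentials. If this equation has no growing mode, the wave is orbitally stable in the energy space for all polynomial times, even when it is a saddle point of the energy. The proof shares the work between two tools. A partial normal form controls the finitely many directions in which the energy is negative, and the energy controls the infinitely many directions which the normal form leaves untouched.

\medskip

Several questions remain. Our constants come from a compactness argument, so we have no explicit time scale beyond all powers of $\varepsilon^{-1}$. We do not know whether these waves are stable for all times, and we expect that they are typically not. Finally, it would be interesting to verify the condition of Theorem~\ref{thm:crit} for the dark solitons and the vortices of the exact harmonic trap.

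\appendix
\section{Appendix}

We prove Lemma~\ref{lem:far}. Its last assertion relies on a Carleman inequality, obtained by the usual commutator method.

\begin{lemma}\label{lem:carl}
If $e^{\rho^2/2}w$ is a Schwartz function and $\tau\geq1$, then
$$
8\tau\int\rho^{2\tau+2}e^{\rho^2}|w|^2\,\dd x\leq\int\rho^{2\tau+2}e^{\rho^2}|(\Delta-\rho^2)w|^2\,\dd x .
$$
\end{lemma}

\begin{proof}
We set $\rho=e^t$, $\phi(t):=\tau t+\rho^2/2$ and $y:=\rho^{(d-2)/2}e^\phi w$. Primes denote derivatives in $t$. We have
$$
\rho^{(d+2)/2}e^\phi(\Delta-\rho^2)w=\mathsf Sy+\mathsf Ty,
$$
where
$$
\mathsf S:=\partial_t^2+\phi'^2-\rho^4-\tfrac{(d-2)^2}4+\Delta_\theta,\qquad\mathsf T:=-2\phi'\partial_t-\phi'',
$$
and $\Delta_\theta=0$ if $d=1$. The function $y$ and its derivatives decay exponentially as $t\to\pm\infty$. Integrating by parts in $L^2(\dd t\,\dd\theta)$, we get
$$
\|\mathsf Sy+\mathsf Ty\|^2\geq2\Re\langle\mathsf Sy,\mathsf Ty\rangle=\iint4\phi''|y'|^2+\big(2\phi'(\phi'^2-\rho^4)'-\phi''''\big)|y|^2 .
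$$
Here $\phi'=\tau+\rho^2$, $\phi''=2\rho^2$ and $\phi''''=8\rho^2$. The coefficient of $|y|^2$ is thus $8\tau\rho^4+8(\tau^2-1)\rho^2\geq8\tau\rho^4$. Since $\dd x=\rho^d\,\dd t\,\dd\theta$, this is the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:far}]
By the global ellipticity of $H_0$, the $w_j$ are Schwartz functions. We will use the identity
\begin{equation}\label{eq:OU}
e^{\rho^2/2}(H_0-\tfrac d2)e^{-\rho^2/2}=x\cdot\nabla-\tfrac12\Delta .
\end{equation}

\step{Step 1: a comparison principle.} Let $y$ be a vector valued Schwartz function such that, in the sense of distributions,
$$
(H_0-\tfrac d2-\lambda)|y|\leq C_N\rho^{-N}e^{-\rho^2/2}\qquad\text{on }\{\rho>1\},\text{ for every }N .
$$
Then $|y|\lesssim\rho^\nu e^{-\rho^2/2}$ at infinity for all $\nu>\lambda$. Indeed, by \eqref{eq:OU}, the function $b:=\rho^\nu e^{-\rho^2/2}$ satisfies
$$
(H_0-\tfrac d2-\lambda)b=(\nu-\lambda+O(\rho^{-2}))\,b .
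$$
The zeroth order coefficient of the operator is positive for large $\rho$. So the maximum principle applies to $|y|-Cb$ outside a large ball.

\step{Step 2: symbol estimates.} By Kato's inequality, Step 1 applies to $y=(w_1,\dots,w_q)$ with $\lambda$ large. Thus the $F_j$ grow at most polynomially. Interior elliptic estimates on balls of radius $1/\rho$ give the same property for all their derivatives. Hence
\begin{equation}\label{eq:Fj}
(x\cdot\nabla-\kappa_j)F_j=\tfrac12\Delta F_j+R_j,\qquad R_j:=\sum_kp_{jk}F_k+e^{\rho^2/2}s_j\in\Sch .
\end{equation}
The derivative $\partial^\alpha F_j$ solves the same equation, with $\kappa_j-|\alpha|$ in place of $\kappa_j$ and $\partial^\alpha R_j$ in place of $R_j$. Applying Step 1 to $e^{-\rho^2/2}\partial^\alpha F_j$, we get $|\partial^\alpha F_j|\lesssim_\alpha\rho^{\kappa_j+1-|\alpha|}$ for $\rho\geq1$. In other words, $F_j$ is a symbol of order $\kappa_j+1$.

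\step{Step 3: the expansion.} The right hand side $G_j$ of the equation in \eqref{eq:Fj} is a symbol of order $\kappa_j-1$. Integrating along rays gives, for $\rho\geq1$,
\begin{equation}\label{eq:ode}
F_j(\rho\theta)=A_{j,0}(\theta)\rho^{\kappa_j}-\rho^{\kappa_j}\int_\rho^\infty G_j(s\theta)\,s^{-\kappa_j-1}\,\dd s,
\end{equation}
where $A_{j,0}$ is smooth and the last term is a symbol of order $\kappa_j-1$.

Assume that $F_j$ equals $\sum_{k<n}A_{j,k}\rho^{\kappa_j-2k}$ plus a symbol of order $\kappa_j+1-2n$. We insert this expansion in $G_j=\frac12\Delta F_j+R_j$ and use \eqref{eq:ode}. We obtain the same statement with $n+1$ in place of $n$, and $A_{j,n}$ depends linearly on $A_{j,n-1}$. This proves the expansion. If $A_{j,0}\equiv0$, all the coefficients vanish and $F_j$ is a Schwartz function.

\step{Step 4: uniqueness.} If all the $s_j$ and all the $A_{j,0}$ vanish, then all the $F_j$ are Schwartz functions, and $|(\Delta-\rho^2)w|\leq C|w|$ on $\R^d$. We apply Lemma~\ref{lem:carl} to each component, with $8\tau>C^2$, and we conclude that $w=0$.
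\end{proof}

\begin{thebibliography}{99}

\bibitem{AK25} {\sc C. Abou Khalil}, \emph{Birkhoff normal form in low regularity for the nonlinear quantum harmonic oscillator}, Nonlinearity 38 (2025), 015020.

\bibitem{AKB24} {\sc C. Abou Khalil, J. Bernier}, \emph{Almost conservation of the harmonic actions for fully discretized nonlinear Klein--Gordon equations at low regularity}, arXiv:2406.12363.

\bibitem{Al75} {\sc J. H. Albert}, \emph{Genericity of simple eigenvalues for elliptic PDE's}, Proc. Amer. Math. Soc. 48 (1975), 413--418.

\bibitem{Bam99} {\sc D. Bambusi}, \emph{On long time stability in Hamiltonian perturbations of non-resonant linear PDEs}, Nonlinearity 12 (1999), 823--850.

\bibitem{BBGI25} {\sc D. Bambusi, J. Bernier, B. Gr\'ebert, R. Imekraz}, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, preprint (2025).

\bibitem{BaGe23} {\sc D. Bambusi, P. G\'erard}, \emph{A Nekhoroshev theorem for some perturbations of the Benjamin--Ono equation with initial data close to finite gap tori}, arXiv:2312.02833.

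\bibitem{BG06} {\sc D. Bambusi, B. Gr\'ebert}, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006), 507--567.

\bibitem{BG22} {\sc J. Bernier, B. Gr\'ebert}, \emph{Birkhoff normal forms for Hamiltonian PDEs in their energy space}, J. \'Ec. polytech. Math. 9 (2022), 681--745.

\bibitem{BGR23} {\sc J. Bernier, B. Gr\'ebert, G. Rivi\`ere}, \emph{Dynamics of nonlinear Klein--Gordon equations in low regularity on $\mathbb S^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 40 (2023), 1009--1049.

\bibitem{BGRo23} {\sc J. Bernier, B. Gr\'ebert, T. Robert}, \emph{Dynamics of quintic nonlinear Schr\"odinger equations in $H^{2/5+}(\mathbb T)$}, arXiv:2305.05236.

\bibitem{Bo74} {\sc J. Bogn\'ar}, \emph{Indefinite inner product spaces}, Springer, 1974.

\bibitem{Ca03} {\sc T. Cazenave}, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics 10, Amer. Math. Soc., 2003.

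\bibitem{CL82} {\sc T. Cazenave, P.-L. Lions}, \emph{Orbital stability of standing waves for some nonlinear Schr\"odinger equations}, Comm. Math. Phys. 85 (1982), 549--561.

\bibitem{CPK10} {\sc M. P. Coles, D. E. Pelinovsky, P. G. Kevrekidis}, \emph{Excited states in the large density limit: a variational approach}, Nonlinearity 23 (2010), 1753--1770.

\bibitem{CR71} {\sc M. G. Crandall, P. H. Rabinowitz}, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971), 321--340.

\bibitem{Cu09} {\sc S. Cuccagna}, \emph{On instability of excited states of the nonlinear Schr\"odinger equation}, Phys. D 238 (2009), 38--54.

\bibitem{FGL13} {\sc E. Faou, L. Gauckler, C. Lubich}, \emph{Sobolev stability of plane wave solutions to the cubic nonlinear Schr\"odinger equation on a torus}, Comm. Partial Differential Equations 38 (2013), 1123--1140.

\bibitem{GIP09} {\sc B. Gr\'ebert, R. Imekraz, \'E. Paturel}, \emph{Normal forms for semilinear quantum harmonic oscillators}, Comm. Math. Phys. 291 (2009), 763--798.

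\bibitem{GSS87} {\sc M. Grillakis, J. Shatah, W. Strauss}, \emph{Stability theory of solitary waves in the presence of symmetry, I}, J. Funct. Anal. 74 (1987), 160--197.

\bibitem{He81} {\sc D. Henry}, \emph{Geometric theory of semilinear parabolic equations}, Lecture Notes in Mathematics 840, Springer, 1981.

\bibitem{KM21} {\sc T. Kappeler, R. Montalto}, \emph{On the stability of periodic multi-solitons of the KdV equation}, Comm. Math. Phys. 385 (2021), 1871--1956.

\bibitem{KPS15} {\sc P. G. Kevrekidis, D. E. Pelinovsky, A. Saxena}, \emph{When linear stability does not exclude nonlinear instability}, Phys. Rev. Lett. 114 (2015), 214101.

\bibitem{KP12} {\sc R. Koll\'ar, R. L. Pego}, \emph{Spectral stability of vortices in two-dimensional Bose--Einstein condensates via the Evans function and Krein signature}, Appl. Math. Res. Express (2012), 1--46.

\bibitem{MM13} {\sc M. Maeda, S. Masaki}, \emph{An example of stable excited state on nonlinear Schr\"odinger equation with nonlocal nonlinearity}, arXiv:1109.2653.

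\bibitem{MS10} {\sc P. Mason, M. Sigalotti}, \emph{Generic controllability properties for the bilinear Schr\"odinger equation}, Comm. Partial Differential Equations 35 (2010), 685--706.

\bibitem{Po44} {\sc L. S. Pontryagin}, \emph{Hermitian operators in spaces with indefinite metric}, Izv. Akad. Nauk SSSR Ser. Mat. 8 (1944), 243--280.

\bibitem{PLEB99} {\sc H. Pu, C. K. Law, J. H. Eberly, N. P. Bigelow}, \emph{Coherent disintegration and stability of vortices in trapped Bose condensates}, Phys. Rev. A 59 (1999), 1533--1537.

\bibitem{We86} {\sc M. I. Weinstein}, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. 39 (1986), 51--67.

\end{thebibliography}
\end{document}
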